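\documentclass[10pt]{amsart}
\usepackage{amssymb,amsfonts}

\newcommand{\CC}{{\mathbb C}}
\newcommand{\RR}{{\mathbb R}}
\newcommand{\ZZ}{{\mathbb Z}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\FF}{{\mathbb F}}
\newcommand{\B}{{\mathcal B}}
\newcommand{\OO}{{\mathcal O}}
\newcommand{\F}{{\mathcal F}}
\newcommand{\m}{{\mathfrak m}}
\newcommand{\bG}{{\overline{\Gamma}}}
\renewcommand{\phi}{\varphi}
\renewcommand{\epsilon}{\varepsilon}
\newcommand{\Rinv}{R^{\rm inv}}
\newcommand{\Rpsc}{R^{\rm psc}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{definition}[thm]{Definition}

\begin{document}

\title[Positive scalar curvature for finite fundamental groups]
{On the Gromov--Lawson--Rosenberg conjecture for finite groups in large dimensions}
\author{Claude}
\date{Autonomous unpublished manuscript}


\begin{abstract}
For every finite group $G$ we prove the Gromov--Lawson--Rosenberg
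conjecture in all but finitely many dimensions. A closed spin manifold
with fundamental group $G$ and large dimension has a metric of positive
scalar curvature if and only if its Rosenberg index vanishes, and if and
only if its universal cover has an invariant metric with invertible
Dirac operator. If the universal cover is not spin there is no
obstruction. The main construction concerns the prime two, where a
bundle of real quadrics is used to divide out one involution at a time.
\end{abstract}

\maketitle

\section{Introduction}

Let $M$ be a closed connected spin manifold of dimension $n$ with finite
fundamental group $G$ and universal cover $\widetilde M$. We write
$\Rpsc(M)$ for the set of metrics of positive scalar curvature (psc) on
$M$, and $\Rinv(\widetilde M)^G$ for the set of $G$-invariant metrics on
$\widetilde M$ with invertible Dirac operator. The Dirac operator of an
invariant metric has an equivariant index, the Rosenberg index
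$\alpha_G(M)\in KO_n(\RR G)$. By the Lichnerowicz formula
$$
\Rpsc(M)\neq\emptyset \ \Longrightarrow\
\Rinv(\widetilde M)^G\neq\emptyset \ \Longrightarrow\ \alpha_G(M)=0 .
$$
The Gromov--Lawson--Rosenberg conjecture for finite groups
\cite{Ro91}, \cite[Conj. 5.1]{RS94} predicts that both arrows can be
reversed when $n\geq5$. It also predicts that there is no obstruction for
manifolds whose universal cover is not spin. Dahl
\cite[Sec. 4]{Da} uses the case of cyclic groups to get from invertible
Dirac operators to positive scalar curvature. We prove the conjecture
for all finite groups once the dimension is large.

\begin{thm}\label{main}
For every finite group $G$ there is a number $n(G)$ with the following
property. Let $M$ be a closed connected manifold with fundamental group
$G$ and $\dim M\geq n(G)$.
\begin{enumerate}
\item If $M$ is spin, then the conditions $\Rpsc(M)\neq\emptyset$,
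$\Rinv(\widetilde M)^G\neq\emptyset$ and $\alpha_G(M)=0$ are equivalent.
\item If $\widetilde M$ is not spin, then $\Rpsc(M)\neq\emptyset$. Here
$M$ need not be orientable.
\end{enumerate}
\end{thm}

For the trivial group the conjecture is due to Gromov and Lawson
\cite{GL} and Stolz \cite{St92}. It is known for spin manifolds when $G$
has periodic cohomology \cite{KS,BGS} or is one of certain $2$-groups of
rank two \cite{Ma}, and in the oriented non-spin case for elementary
abelian $2$-groups \cite{Jo}. In dimensions above the rank of $G$ it is
known for elementary abelian groups of odd order \cite{BR,Ha16}, and in
the non-spin case for abelian groups of odd order \cite{Ha21}. These
proofs rest on computations for the group in question. For general finite
groups Rosenberg and Stolz \cite{RS95} proved a stable version, in which
$M$ is multiplied by an unspecified number of Bott manifolds. For
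infinite groups the conjecture is false \cite{Sc}.

Our proof gives no value for $n(G)$, and it does not treat non-spin
manifolds whose universal cover is spin.

We handle the two parts of the Theorem in parallel. In the \emph{spin
case} $\Omega_*(BG)$ denotes spin bordism and $b$ is the class of a Bott
manifold, a simply connected spin $8$-manifold with $\hat A=1$. In the
\emph{oriented case} $\Omega_*(BG)$ denotes oriented bordism twisted by a
fixed character $G\to\{\pm1\}$, and we set $b=0$. Let
$\Omega^+_*(BG)$ consist of the classes with a psc representative, and put
$$
Q_*(G)=\Omega_*(BG)/\Omega_*^+(BG).
$$
Theorem \ref{main} will follow from a finiteness statement.

\begin{thm}\label{fg}
For every finite group $G$ the $\ZZ[b]$-module $Q_*(G)$ is finitely
generated.
\end{thm}

The idea is to allow group actions with fixed points of codimension at
least three. Modulo positive scalar curvature a free action of a
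$2$-group can then be replaced by actions pulled back from finitely
many compact models, and such pullbacks are controlled by the homology of
finite complexes. Section \ref{Sec:Constructions} contains the geometric
constructions, the central one being Proposition \ref{step}. In Section
\ref{Sec:Two} we iterate it and prove Theorem \ref{fg} at the prime two.
Odd primes need a different argument, based on equivariant complex
bordism, which is given in Section \ref{Sec:Odd}. The two Theorems are
deduced in Section \ref{Sec:Proof}.

\section{Constructions}
\label{Sec:Constructions}

For a $\Gamma$-space $Y$ we write $Y_\Gamma=E\Gamma\times_\Gamma Y$. Maps,
bundles, sections and metrics on $\Gamma$-spaces are understood to be
equivariant. Overall signs of bordism classes play no role and are
ignored.

\subsection{Twisted structures}

In the spin case let $\B$ be the second Postnikov stage of $BO$ and let
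$R=ko_{(2)}$. In the oriented case let $\B$ be the first stage and let
$R=H\ZZ_{(2)}$. A \emph{twist} on $Y$ is a map $\tau:Y_\Gamma\to\B$.
Twists can be added and subtracted, and a virtual vector bundle $\xi$
defines a twist $w(\xi)$. A \emph{$\tau$-structure} on a $\Gamma$-manifold
$\phi:P\to Y$ is a homotopy $w(TP)\simeq\phi^*\tau$. The bordism group of
closed free $\Gamma$-manifolds with these data is
$\Omega^\tau_*(Y_\Gamma)$. In particular
$\Omega_*(BG)=\Omega_*^{\tau_G}(BG)$, where $\tau_G$ is zero in the spin
case and is the fixed character in the oriented case. There is an
orientation map to twisted $R$-homology, see \cite{HJ}.

\begin{lemma}\label{bundles}
The map $\Omega^\tau_*(Y_\Gamma)_{(2)}\to R^\tau_*(Y_\Gamma)$ is onto. Its
kernel is generated by classes $P\to P_0\to Y$, where $P\to P_0$ is a
bundle of free $\Gamma$-manifolds with psc fibre and a structure group of
isometries.
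\end{lemma}

\begin{proof}
Localize at $2$ and set $A=Y_\Gamma$. In the spin case we use two known
theorems. The twisted Anderson--Brown--Peterson splitting of Hebestreit
and Joachim \cite{HJ} shows that $\Omega_*^\tau\to ko_*^\tau$ is onto for
all pairs of spaces over $\B$. For $\tau=0$ Stolz \cite{St94} shows that
the kernel consists of $\HH P^2$-bundles with structure group $PSp(3)$.
Applied to Thom spaces over finite subcomplexes, his theorem also covers
twists which lift to $BO$.

Let $A'\to A$ be the pullback of the fibration $BO\to\B$ along $\tau$. A
$\tau$-structure provides a lift to $A'$, so a class $x$ in the kernel
comes from some $x'\in\Omega^\tau_*(A')$. The image of $x'$ in
$ko^\tau_*(A')$ is the boundary of an element of $ko^\tau_{*+1}(A,A')$.
Lift this element to bordism and subtract its boundary from $x'$. Then
$x'$ lies in the kernel over $A'$, where Stolz's theorem applies.

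The oriented case is known, compare \cite{RS01,Fu}, and we recall the
argument. Passing to a Thom space we may take $\tau=0$. By Wall \cite{Wa},
$MSO$ is a wedge of Eilenberg--MacLane spectra for $\ZZ_{(2)}$ and
$\ZZ/2$, and its torsion is spanned by hypersurfaces dual to $w_1$ in
$\CC P^{2k}$-bundles, $k\geq1$, with structure group generated by complex
conjugation. Such a hypersurface is the bundle over an element of order at
most two in $\Omega^{SO}_*(B\ZZ/2)$. All classes of positive degree have
psc representatives \cite{GL}. So for each summand of positive degree the
bottom sphere or Moore spectrum lifts along a transfer map for bundles
with psc fibre. These transfers are maps of $MSO$-modules. Multiplying
the lifts by the bottom summand $H\ZZ\to MSO$ we get a splitting of $MSO$
in which all other summands factor through transfers.
\end{proof}

Let $c\in\Gamma$ be an involution, $C=\langle c\rangle$, and $y\in Y^c$.
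The restriction of a twist to $y$ gives an element of $[BC,\B]$, which we
call its \emph{charge} at $(c,y)$. This group is $\ZZ/4$ in the spin case
and $\ZZ/2$ in the oriented case. The charge of $w(\xi)$ is the dimension
of the $(-1)$-eigenspace of $c$ on $\xi_y$.

Suppose $c$ is central and set $\bG=\Gamma/C$. A \emph{descent} of a twist
$\rho$ on a $\Gamma$-manifold $X$ is a twist on the $\bG$-space $X/C$
together with a homotopy from its pullback to $\rho$.

\begin{lemma}\label{descent}
Suppose $\rho$ has charge zero at $(c,x)$ for all $x\in X^c$. In the spin
case the homotopy classes of descents correspond to the sections of a
$\bG$-equivariant double cover of $X^c$, which is natural and additive in
$\rho$. In the oriented case there is exactly one class.
\end{lemma}

\begin{proof}
The space $(X/C)_\bG$ is the homotopy pushout of
$X_\Gamma\leftarrow (X^c)_\Gamma\to (X^c)_\bG$, so we may assume $X=X^c$.
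Then $X_\Gamma\to X_\bG$ is a fibration with fibre $BC$. The descents over
one fibre form a torsor for the loop space of
$\operatorname{Map}_*(BC,\B)$. This loop space is homotopy discrete, with
components $H^1(BC;\pi_2\B)$.
\end{proof}

\subsection{Removing fixed points}

Call a $G$-manifold \emph{admissible} if it has a $\tau_G$-structure and
the fixed set of each $g\neq1$ has codimension at least three. Let $\OO_*$
be the bordism group of closed admissible manifolds, and let $\OO^+_*$
consist of the classes represented by a manifold with an invariant psc
metric. The following is a version of Hanke's equivariant bordism
principle \cite{Ha08}.

\begin{prop}\label{remove}
The map $Q_*(G)\to\OO_*/\OO^+_*$ is injective.
\end{prop}

\begin{proof}
Let $Z$ be an admissible bordism from $N$, which has an invariant psc
metric, to a free $G$-manifold $M$. Suppose $H\neq1$ is a maximal isotropy
group of $Z$. Choose a handle decomposition of the manifold $Z^H/N_G(H)$
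relative to its boundary. Thickened by the normal bundle $\nu$ of $Z^H$, it
builds a regular neighbourhood of $N\cup G\cdot Z^H$ from a collar of $N$
with handles $G\times_H(D^i\times D(\RR^j\oplus\nu))$. Since
$\operatorname{rk}\nu\geq3$, the equivariant surgery theorem
\cite{BB,Ha08} gives an invariant psc metric on the other boundary of the
neighbourhood. The rest of $Z$ has fewer orbit types. After finitely many
steps the bordism is free.
\end{proof}

\subsection{Pulling back from a compact model}

\begin{definition}
A \emph{family} over a quotient $\Gamma=G/G_0$ consists of a closed
$\Gamma$-manifold $Y$ with a twist $\tau$, a closed $G$-manifold $O$, a
smooth map $f:O\to Y$, and a homotopy
$$
w(TO)+f^*(\tau-w(TY))\simeq\tau_G .
$$
We require that $O^g$ has codimension at least three for
$1\neq g\in G_0$. The \emph{charges of the family} are those of
$\tau-w(TY)$.
\end{definition}

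Let $P\to Y$ represent a class in $\Omega^\tau_*(Y_\Gamma)$. Since $P$ is
free we can make the map transverse to $f$. The $G$-manifold
$f^!P=P\times_YO$ has a $\tau_G$-structure. Its isotropy groups lie in
$G_0$ and have the same normal representations as in $O$, so it is
admissible. This defines a homomorphism
$f^!:\Omega^\tau_*(Y_\Gamma)\to\OO_*$. It sends the bundles of Lemma
\ref{bundles} to bundles with the same fibre, and these have invariant psc
metrics once the fibre is shrunk. We therefore get a $\ZZ[b]$-linear map
\begin{equation}\label{pullback}
f^!:R^\tau_*(Y_\Gamma)\to(\OO_*/\OO^+_*)_{(2)} .
\end{equation}

\subsection{Dividing by an involution}\label{Sub:step}

Consider a family over $\Gamma$, a central involution $c\in\Gamma$, and a
$\Gamma$-invariant component $Y_0$ of $Y^c$ with normal bundle $\nu$.
Suppose $W$ is a bundle over $Y_0$ of rank at least three on which $c$ acts
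by $-1$, and whose charge at $c$ equals that of the family. From these
data we construct a family over $\bG=\Gamma/C$.

Set $V=\nu\oplus W$ and write its vectors as $v=(v_1,v_2)$. The twist
$\rho=\tau-w(V)$ on $Y_0$ has charge zero at $c$. Let $\mu$ be the real
$\bG$-line bundle whose sphere bundle $S(\mu)$ is the double cover of Lemma
\ref{descent}. In the oriented case $\mu$ is trivial, and both unit
vectors stand for the unique descent.

Near $f^{-1}(Y_0)$ write $f(o)=\exp_{f_0(o)}f_1(o)$ with $f_0(o)\in Y_0$
and $f_1(o)\in\nu$. Choose a small regular value $\epsilon>0$ of $|f_1|$,
and let $\Sigma\to Y_0$ be the sphere bundle of radius $\epsilon$ in
$V\oplus\mu$. The map $\Sigma\to Y$, $(v,\theta)\mapsto\exp v_1$, is
transverse to $f$. We set
$$
O'=\Sigma\times_YO .
$$
An element of $G$ which maps to $c$ and fixes a point of $O'$ acts by $-1$
on the subspace $W$ of the tangent space. So its fixed set has codimension
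at least three.

We have $\Sigma^c\cong S(\mu)$, and $T\Sigma=V\oplus TY_0$ along this set.
The tautological section of $S(\mu)$ over $\Sigma^c$ thus determines a
descent $\kappa$ of $\tau-w(T\Sigma)$ to $K=\Sigma/C$. Choose a smooth map
from $\Sigma$ to a representation of $\bG$ which induces a topological
embedding of $K$. As a finite $\bG$-complex, $K$ is an equivariant retract
of a compact neighbourhood with smooth boundary. Let $Y'$ be the double of
this neighbourhood. We have maps $j:\Sigma\to Y'$ and $r:Y'\to K$ such that
$rj$ is the quotient map. Put
$$
\tau'=w(TY')+r^*\kappa ,
$$
and let $f':O'\to Y'$ be induced by $j$. This is a family over $\bG$.

\begin{prop}\label{step}
In $\OO_*$ we have
$$
f^!\,\Omega^\tau_*((Y_0)_\Gamma)\ \subset\ \OO^+_*+
(f')^!\,\Omega^{\tau'}_*(Y'_\bG).
$$
\end{prop}

The proof consists of three lemmas. A \emph{regular manifold} is a compact
$\Gamma$-manifold $P$ with isotropy groups in $C$, a map $\phi:P\to Y_0$, a
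$\tau$-structure, and a section $v$ of $\phi^*V$ whose derivative identifies
the normal bundle of $P^c$ with $V$. We map $P$ to $Y$ by $\exp v_1$. This
map is transverse to $f$ along $P^c$ as soon as $\phi|_{P^c}$ is transverse
to $f_0$. Since $\bG$ acts freely on $P^c$ and $\Gamma$ acts freely on its
complement, transversality can always be achieved. The pullback $f^!P$ is
admissible for the same reason as above. So $f^!$ extends to bordism
classes of regular manifolds.

\begin{lemma}\label{PT}
If $P'$ is closed and regular and $v$ vanishes only on the fixed set $F$
of $c$, then $f^!P'$ lies in the image of $(f')^!$.
\end{lemma}

\begin{proof}
Along $F$ we have $TP'=TF\oplus V$, so the $\tau$-structure is a homotopy
$\rho\simeq w(TF)$. This is a descent of $\rho$, and so defines a unit
section $\theta$ of $\mu$ over $F$. Extend it to a section over $P'$.
Normalizing $(v,\theta)$ gives a map $\pi:P'\to\Sigma$.

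The map $\pi$ is injective on $C$-orbits and on normal vectors of $F$. Hence
there is a map $\iota:P'\to E$ to the free part $E$ of a large
representation of $\bG$ such that $(\pi,\iota)$ embeds $P'$ in
$\Sigma\times E$. Over $F$ the group $C$ acts trivially on the normal
bundle $\lambda$, so $\lambda$ is pulled back from $P'/C$. The
$\tau$-structure of $P'$ then exhibits $w(TE-\lambda)$ as a descent of
$\tau-w(T\Sigma)$. By the choice of $\theta$ and Lemma \ref{descent} this
descent agrees with $\pi^*\kappa$.

On a tubular neighbourhood $\mathcal U$, the manifold $P'$ is the zero set
of the tautological section of $\lambda$. The bundle, the section and the
homotopy $w(TE-\lambda)\simeq\kappa$ are defined on
$\mathcal U/C\subset K\times E$. Pull them back by $r$ to an open subset of
$Y'\times E$, where $\bG$ acts freely, and perturb the section to be smooth
and transverse. Its zero set $P''$ is closed and has a $\tau'$-structure.
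We may assume that $P''\to Y'$ is transverse to $j$ and to $f'$. Then
$P''\times_{Y'}\Sigma$ is the zero set of a small perturbation of the
tautological section on $\mathcal U$. The isotropy groups act trivially on
$\lambda$, so a generic homotopy of sections cuts out a regular bordism
from this manifold to $P'$. Therefore
$f^!P'=f^!(P''\times_{Y'}\Sigma)=(f')^!P''$.
\end{proof}

Now let $\phi:P\to Y_0$ be a closed free manifold with a $\tau$-structure.
Choose a transverse section $v$ of $V$ over $P$. Let $\widetilde N$ be its
zero set and $N=\widetilde N/C$. Let $\ell$ be the line bundle on $N$ with
$S(\ell)=\widetilde N$, so that $c$ acts on $\ell$ by $-1$. Then $c$ acts
trivially on $\ell\otimes\mu\otimes V$ and $\bG$ acts freely on $N$, so this
bundle has a transverse section $\alpha=(\alpha_1,\alpha_2)$. We are going
to cancel the zeros of $v$ against the family of quadrics
$$
Z=\{(v,t,\theta)\in V\oplus\ell\oplus\mu \ :\
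|v|^2+|t|^2+|\theta|^2=\epsilon^2,\ \ t\theta=\langle v,\alpha\rangle\}
\longrightarrow N .
$$

\begin{lemma}\label{quadric}
The space $Z$ is a closed regular manifold, and $P$ is regularly bordant
to $Z\sqcup P'$ for some $P'$ as in Lemma \ref{PT}.
\end{lemma}

\begin{proof}
Suppose the fibre derivatives of the two equations are dependent at a point
of $Z$, say $(-\alpha,\theta,t)=s(v,t,\theta)$. Then
$t\theta=-s|v|^2=st^2=s\theta^2$, which forces $s=0$. So $\alpha$, $t$ and
$\theta$ vanish and $v\neq0$, and the derivative
$\langle v,\nabla\alpha\rangle$ along $N$ is non-zero. Thus $Z$ is smooth
and
$$
TZ\oplus\RR\oplus(\ell\otimes\mu)\cong TN\oplus V\oplus\ell\oplus\mu .
$$
The section $v$ on $Z$ vanishes transversally along two sets. One is the
fixed set $Z^c\cong S(\mu)$, and the other is a copy of
$S(\ell)=\widetilde N$. Using $v$ as normal coordinate we identify
neighbourhoods of $\widetilde N$ in $Z$ and in $P$.

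We claim that the $\tau$-structure which $P$ induces near $\widetilde N$
extends over $Z$. Consider the twist
$$
\chi=\rho-w(TN)-w(\ell+\mu-\ell\otimes\mu)
$$
on $N$. The fibration $N_\Gamma\to N_\bG$ has the section
$\widetilde N_\Gamma\to N_\Gamma$, and $N_\Gamma\simeq N_\bG\times BC$. The
given structure is a null-homotopy of $\chi$ along the section, and it is
enough to extend this to $N_\Gamma$. The virtual bundle
$\ell+\mu-\ell\otimes\mu$ has charge zero, $w_1=0$ and
$w_2=w_1(\ell)w_1(\mu)$. In the spin case it therefore descends over a loop
in $N_\bG$ exactly when $\mu$ is trivial on the loop. So its double cover
is $S(\mu)$, the same as that of $\rho$. By Lemma \ref{descent} the twist
$\chi$ is in both cases pulled back from $N_\bG$. Any null-homotopy along
the section then extends, which proves the claim.

Remove the two neighbourhoods of $\widetilde N$, reverse the structure on
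what remains of $Z$, and glue. The result $P'$ has a section $v$ which
vanishes only on $Z^c$. The trace of this connected sum along
$\widetilde N$ gives the required bordism.
\end{proof}

\begin{lemma}\label{clifford}
After a homotopy of $\phi$, and for suitable $\alpha$, we have
$f^!Z\in\OO^+_*$.
\end{lemma}

\begin{proof}
Choose $\alpha_2$ transverse, with zero set $N_0$, and use it as fibre
coordinate on a tubular neighbourhood of $N_0$. Arrange that $\phi|_N$ is
constant on the normal discs and transverse both to $f_0$ and to the
restriction of $f_0$ to $\{|f_1|=\epsilon\}$. Take $\alpha_1$ constant on
the normal discs. For small $\delta>0$ let $\mathcal W$ be the set of
$(v,t,\theta,o)\in(V\oplus\ell\oplus\mu)\times O$ with
$$
\exp v_1=f(o),\qquad t\theta=\langle v,\alpha\rangle,\qquad
\delta^2-|\alpha_2|^2\leq|v|^2+|t|^2+|\theta|^2\leq\epsilon^2 .
$$
For generic $\alpha_1$ and $\delta$ these conditions are regular and
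$\mathcal W$ is a compact manifold with boundary. Where $v_1\neq0$ this
follows from Sard's theorem. Where $v_1=0$ the function
$t\theta-\langle v_2,\alpha_2\rangle$ is singular only at
$v_2=\alpha_2=0$, $t=\theta=0$, and such points have been removed. On the
two boundaries the points with $v_1=0$ are regular by the computation in
Lemma \ref{quadric} and by (\ref{torus}) below.

The formula for $TZ$ also gives a $\tau_G$-structure on $\mathcal W$.
Elements of $G_0$ have the same normal representations as in $O$. An
element over $c$ acts by $-1$ on a hyperplane in $W\oplus\ell$ tangent to
$\mathcal W$, and all other elements act freely. So $\mathcal W$ is an
admissible bordism from $f^!Z$ to its inner boundary $\mathcal C$.

It remains to find an invariant psc metric on $\mathcal C$. Let
$B=N_0\times_{Y_0}\{|f_1|<\epsilon\}$, and on $B$ set $h=\delta^2-|f_1|^2$
and $a=\langle f_1,\alpha_1\rangle$. In the fibre variables
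$$
\mathbf v=(v_2,t)\in W\oplus\ell,\qquad
\mathbf a=(-\alpha_2,\theta)\in\ell\otimes\mu\otimes(W\oplus\ell)
$$
the equations of $\mathcal C$ are $|\mathbf v|^2+|\mathbf a|^2=h$ and
$\langle\mathbf v,\mathbf a\rangle=a$. For each of the two unit vectors $u$
of $\ell\otimes\mu$ put $x_u=\mathbf v+u\mathbf a$ and $h_u=h+2ua$. The
equations become
\begin{equation}\label{torus}
|x_u|^2=h_u,\qquad |x_{-u}|^2=h_{-u}.
\end{equation}
Regularity says that $B'=\{h_u\geq0,\ h_{-u}\geq0\}$ is a compact manifold
with corners. Over its interior $\mathcal C$ is a bundle with fibre
$S^k\times S^k$, where $k=\operatorname{rk}W\geq3$, and over each face one
of the spheres collapses. The group $G$ and the structure group act
orthogonally on the spheres and may interchange them.

Use $r_u=\sqrt{h_u}$ as collar coordinates on $B'$, and choose an invariant
metric $g_{B'}$ which is a product with $dr_u^2$ near the faces and corners.
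Let $\psi$ be a torpedo function, so that $dr^2+\psi(r)^2g_{S^k}$ is a smooth
psc metric on $\RR^{k+1}$ and $\psi$ is constant for large $r$. With the
horizontal spaces of an invariant connection define
$$
g_s=s^2g_{B'}+\psi(sr_u)^2g_{S^k}+\psi(sr_{-u})^2g_{S^k}.
$$
This is a smooth invariant metric on $\mathcal C$. As $s\to\infty$ the
curvatures of the base and of the connection tend to zero uniformly. Near
any point $g_s$ then approaches a product of a Euclidean space with two
factors, each a torpedo or a round $S^k$. So $g_s$ has positive scalar
curvature for large $s$.
\end{proof}

Lemmas \ref{PT}, \ref{quadric} and \ref{clifford} together prove
Proposition \ref{step}.

\section{Finite generation at the prime two}
\label{Sec:Two}

In this section $G$ is a $2$-group and all homology groups are localized
at $2$.

\begin{thm}\label{two}
The module $Q_*(G)_{(2)}$ is finitely generated over $\ZZ_{(2)}[b]$.
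\end{thm}

To iterate Proposition \ref{step} we have to move cycles into the fixed
sets of involutions, and we have to make sure that the bundle $W$ exists at
every stage. Both are done with Euler classes on a flag manifold, in the
manner of Quillen \cite{Qu}.

\subsection{Localization at involutions}

Choose an embedding $\Gamma\subset Sp(d)$ and let $X=Sp(d)/Sp(1)^d$, with
tautological quaternionic line bundles $H_1,\dots,H_d$. These have Euler
classes $p_i\in R^4(X_\Gamma)$. Let $\zeta_i$ be the adjoint $3$-plane
bundle of $H_i$. By the Leray--Hirsch theorem
$R^\tau_*((Y\times X)_\Gamma)\to R^\tau_*(Y_\Gamma)$ is onto for all $Y$.

Let $Y$ be a closed $\Gamma$-manifold with a twist and a map to $X$. The
cohomology of $Y_\Gamma$ with coefficients in $\ZZ/2$, or in $\ZZ$ twisted by
a line bundle, is finitely generated over $\ZZ[p_1,\dots,p_d]$ by the
theorem of Venkov and Quillen \cite{Qu}. Above the dimension of $Y$ it is
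annihilated by a power of $|\Gamma|$. The spectrum $R/b^a$ has finitely many
homotopy groups, where we read $R/b^a=R$ in the oriented case. The
Atiyah--Hirzebruch spectral sequence therefore shows the following.
\begin{itemize}
\item[(N)] The part of the Pontryagin dual of $(R/b^a)^\tau_*(Y_\Gamma)$ in
sufficiently large degrees is finitely generated over $\ZZ[p_1,\dots,p_d]$.
\end{itemize}

Each isotropy group $\Gamma_y$ acts on the lines $H_i$ and so becomes a
subgroup of $Sp(1)^d$, up to conjugacy. For $1\neq z\in\{\pm1\}^d$ let
$Y^z$ be the set of $y$ with $z\in\Gamma_y$. It is a disjoint union of
manifolds $\Gamma\times_{\Gamma_0}Y_0$, where $Y_0$ is a component of the
fixed set of an involution $c$ and $\Gamma_0$ is its stabilizer. Since $c$
is determined by $z$ and $Y_0$, it is central in $\Gamma_0$.

\begin{lemma}\label{localize}
The cokernel of $\bigoplus_zR^\tau_*(Y^z_\Gamma)\to R^\tau_*(Y_\Gamma)$ is
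finitely generated over $\ZZ_{(2)}[b]$.
\end{lemma}

\begin{proof}
Let $\overline F$ be the cokernel reduced modulo $2$ and $R_{>0}$. By
Nakayama's lemma it suffices to show that $\overline F$ vanishes in large
degrees. It is a subquotient of $(R/b)^\tau_*(Y_\Gamma)$, so by (N) its dual
is in large degrees a finitely generated $\FF_2[p_1,\dots,p_d]$-module.

Fix $z$. By the Peter--Weyl theorem there is a representation $U$ of
$Sp(1)^d$ on which $z$ acts by $-1$, and in which every isotropy group not
containing $z$ fixes a non-zero vector. The Euler class of $U$ vanishes on
each orbit outside $Y^z$. So it acts nilpotently on
$R^\tau_*(Y_\Gamma,Y^z_\Gamma)$, and hence on $\overline F$. Restriction to
$\{\pm1\}^d$ shows that the mod $2$ Euler class of $U^{\oplus4}$ is a
product of linear forms $p_I=\sum_{i\in I}p_i$ with $\prod_{i\in I}z_i=-1$.

At a non-zero point of $\overline{\FF}_2^{\,d}$ the sets $I$ with $p_I=0$
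form a proper subgroup of the character group of $\{\pm1\}^d$. If $z\neq1$
is annihilated by this subgroup, then the product belonging to $z$ does not
vanish at the point. So the dual of $\overline F$ is supported at the origin
and vanishes in large degrees.
\end{proof}

\subsection{Tame families}

In the oriented case we call every family \emph{tame}. In the spin case a
family is \emph{tame} if it satisfies one of the following conditions.
\begin{enumerate}
\item[(I)] The isotropy groups of $Y$ are cyclic, and each charge of the
family is the charge, at the same $(c,y)$, of some vector bundle on $Y$.
\item[(II)] The isotropy groups of $Y$ are elementary abelian and all
charges of the family vanish.
\end{enumerate}

\begin{prop}\label{tame}
For a tame family the image of (\ref{pullback}) is finitely generated over
$\ZZ_{(2)}[b]$.
\end{prop}

\begin{proof}
We use induction on $|\Gamma|$, for all $G$ at once. If $\Gamma=1$ then
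$R^\tau_*(Y)$ is itself finitely generated. Otherwise multiply $Y$ and $O$
by $X$. This does not change the image, and it preserves tameness since $TX$
has vanishing charges. By Lemma \ref{localize} it is enough to consider the
classes coming from one manifold $\Gamma\times_{\Gamma_0}Y_0$. Their
pullbacks are induced from the preimage of $\Gamma_0$ in $G$. Induction of
group actions preserves admissibility and positive scalar curvature, so we
may assume $\Gamma_0=\Gamma$.

Let $H$ be one of the $H_i$ on which $c$ acts by $-1$ over $Y_0$. In case
(II) take $W=H$. In the other cases there is a bundle $\xi$ with the charge
of the family at $c$. (In the oriented case every twist comes from a line
bundle.) We then let $W$ be the sum of $H$ and the $(-1)$-eigenbundle of $c$
in $\xi|_{Y_0}$. Since $\ZZ_{(2)}[b]$ is Noetherian, Proposition \ref{step}
completes the induction once we know that the new family is tame. There
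are maps $Y'\to K\to Y_0$, so the conditions on the isotropy groups are
inherited. It remains to check the charges.

In case (I) an involution of $\bG$ which fixes $y\in Y_0$ lifts to an
element of order four, because $\Gamma_y$ is cyclic and contains $c$. The
adjoint bundle of $H$ is a $\bG$-bundle, and the involution acts on it as a
rotation by $\pi$. So this bundle has charge $2$. If the charge of the new
family is odd, then the line bundle given by the first Stiefel--Whitney
class of $r^*\kappa$ has charge $1$. Hence all charges are realized.

In case (II) the restriction of $\tau-w(TY)$ to $B\Gamma_y$ is trivial,
since the mod $2$ cohomology of an elementary abelian group is detected on
subgroups of order two in degrees $\leq2$. The twist $w(H)$ is trivial too.
So $\rho$ restricts to $w(TY_0)$, which descends, and $\Gamma_y$ acts
trivially on $\mu_y$. From $T\Sigma\oplus\RR=TY\oplus H\oplus\mu$ we see that
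$\tau-w(T\Sigma)$ has vanishing charges. An involution fixing a point of $K$
lifts to an involution fixing a point of $\Sigma$ above it. So the charges
of $\kappa$ vanish.
\end{proof}

\subsection{Proof of Theorem \ref{two}}

A closed $G$-manifold $Y$ defines a family over $G$ with $O=Y$,
$f=\operatorname{id}$ and $\tau=\tau_G$. In the oriented case we take $Y$ to
be a point, and the Theorem follows from Propositions \ref{remove} and
\ref{tame}. In the spin case it follows in the same way from the next
Lemma, which provides one family of each type.

\begin{lemma}
There are closed $G$-manifolds $Y_{\rm I}$ and $Y_{\rm II}$ such that
$ko_*((Y_{\rm I}\sqcup Y_{\rm II})_G)\to ko_*(BG)$ is onto, the isotropy
groups of $Y_{\rm I}$ are cyclic, those of $Y_{\rm II}$ are elementary
abelian, and $TY_{\rm II}$ has vanishing charges.
\end{lemma}

\begin{proof}
Let $X$ be the flag manifold for $G$. Consider the bundles $\zeta_i$, and
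for $i<j$ the sum of all $H_i^{\otimes s}\otimes H_j^{\otimes t}$ with
$0\leq s,t\leq|G|$ not both even. Of two roots of unity of $2$-power order
one is a power of the other. So each element of an isotropy group fixes a
non-zero vector in each of these bundles. On the other hand, a subgroup of
an isotropy group which fixes a non-zero vector in all of them is cyclic.
Indeed it is abelian because of the $\zeta_i$. If it contained a
four-group, this would project onto $\{\pm1\}^2$ for some pair $i<j$ and
would have no fixed vector in the corresponding bundle.

Let $U$ be the sum of eight copies of one of the bundles, of rank $8u$ and
with Euler class $e$. Let $Y$ be a closed $G$-manifold over $X$ and
$F=ko_*(Y_G)$. The class $b^ue\in ko^0(X_G)=KO^0(X_G)$ comes from the
equivariant $KO$-Euler class of $U$. On each orbit this is a virtual
representation with character zero, so it is nilpotent. Hence for some $a$
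and all large $k$ the module $e^kF$ lies in the kernel $F[b^a]$ of $b^a$.
This kernel is a quotient of $(ko/b^a)_*(Y_G)$ and is finite in each degree,
so it is Artinian by (N). Thus $e^kF=e^{2k}F$ for large $k$, and
$$
F=\ker(e^k)+F[b^a].
$$
By the Gysin sequence the first summand comes from the sphere bundle of
$U^{\oplus k}$ over $Y$. Starting with $Y=X$ we do this for each bundle in
turn, and call the final manifold $Y_{\rm I}$. Its isotropy groups are
cyclic, and $ko_*(X_G)$ is generated by its image together with the classes
killed by one fixed power $b^a$.

The latter classes are boundaries of classes in $(ko/b^a)_*(X_G)$. So it
suffices to find $Y_{\rm II}\to X$ which is onto in $(ko/b^a)$-homology of
the Borel constructions. For each $i$ pass to the bundle of real lines in
$\zeta_i$. This is onto by the Becker--Gottlieb transfer, as
$\chi(\RR P^2)=1$. Now $\zeta_i=\lambda\oplus\lambda^\perp$. An elementary
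abelian group with a fixed point acts trivially on $\zeta_i$ there. By
Quillen's theorem \cite{Qu} the Euler classes of $\lambda^{\oplus4}$ and
$(\lambda^\perp)^{\oplus4}$ are then nilpotent in mod $2$ cohomology, and so
they act nilpotently on $(ko/b^a)$-homology. We can therefore pass to the
sphere bundles of large multiples of $\lambda$ and $\lambda^\perp$. On the
resulting manifold $Y$ the isotropy groups act trivially on every $\zeta_i$,
so they lie in $\{\pm1\}^d$. Finally let $Y_{\rm II}$ be the sphere bundle
of $TY^{\oplus3}\oplus\RR$. It has a section over $Y$, and its tangent
bundle is stably $TY^{\oplus4}$.
\end{proof}

\section{Finite generation at odd primes}
\label{Sec:Odd}

In this section $p$ is an odd prime and everything is localized at $p$.

\begin{thm}\label{odd}
If $G$ is a $p$-group, then $Q_*(G)_{(p)}$ is finitely generated over
$\ZZ_{(p)}[b]$.
\end{thm}

We first describe the complex bordism of manifolds with a torus action. We
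then show that almost all generators of $MU_*(BG)$ can be taken to be
quotients of sphere bundles.

\subsection{A filtration}

Let $L=MU_*$ and $I_n=(v_0,\dots,v_{n-1})$, where $v_0=p$. Let $T$ be a torus
of rank $d$. We write $A=MU^T_*$ and $A_H=MU^H_*$ for the homotopical
bordism rings of tom Dieck \cite{tD}, and $e_\chi\in A$ for the Euler class
of a character. The following facts about finite $H\subset T$ are known,
see \cite{Co,tD,HM}.
\begin{enumerate}
\item[(a)] The ring $A_H$ is free over $L$, and $A_H=A/J_H$. The ideal $J_H$
is generated by the Euler classes of any set of generators of the character
group of $T/H$, and a basis gives a regular sequence. The completion of $A$
at $J_1$ is $\Lambda=L[[e_1,\dots,e_d]]$.
\item[(b)] The groups $MU^T_*(X)$ are comodules over the flat Hopf algebroid
$(A,MU^T_*MU_T)$. The two images of $e_\chi$ in $MU^T_*MU_T$ differ by a unit.
\item[(c)] Inverting the Euler classes of the non-trivial characters in $A_H$
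gives the coefficient ring $\Phi_H$ of the geometric fixed points. It is a
polynomial ring over $L$ with some variables inverted. By faithfully flat
descent the comodules over $\Phi_H$ are extended from $MU_*MU$-comodules.
\end{enumerate}
We also need Landweber's theorem \cite{La} that a finitely presented
$MU_*MU$-comodule has a finite filtration whose quotients are shifts of
$L/I_n$, $n<\infty$.

Let $D_{H,n}$ be the image of $A$ in $\Phi_H/I_n$. These are quotients by the
invariant prime ideals of Hausmann and Meier \cite{HM}; see \cite{Li} for
related exactness results. Call an $A$-module \emph{good} if it has a
resolution by finitely generated free modules and its higher Tor groups
with $\Lambda$ vanish. This property passes to extensions and to kernels of
surjections. Let $\F$ be a finite set of finite $p$-subgroups of $T$, closed
under taking subgroups. A comodule is \emph{supported in $\F$} if it is
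annihilated by a product of ideals $J_H$ with $H\in\F$.

\begin{prop}\label{filtration}
The modules $D_{H,n}$, $H\in\F$, are good. Every finitely presented comodule
$M$ supported in $\F$ has a finite filtration whose quotients are shifts of
these modules.
\end{prop}

\begin{proof}
We use induction on $\F$. Let $H\in\F$ be maximal and $\F'=\F-\{H\}$. Choose
a product $f$ of Euler classes of characters non-trivial on $H$ such that
$A_H[1/f]=\Phi_H$ and $f\in J_{H'}$ for all $H'\in\F'$. By (a), a comodule
supported in $\F$ and killed by a power of $f$ is supported in $\F'$.

The module $A_H/I_n$ has a Koszul resolution. For a suitable basis of
characters its tensor product with $\Lambda$ is the Koszul complex of
$v_0,\dots,v_{n-1}$ and $[q_1](e_1),\dots,[q_d](e_d)$, where the $q_i$ are
powers of $p$. We check that this sequence is regular. Let $\Lambda_{n,j}$
be the quotient of $(L/I_n)[[e_1,\dots,e_j]]$ by the first $j$ series, and
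suppose that $v_n$ is regular on $\Lambda_{n,j-1}$ for all $n$. The lowest
coefficient of $[q_j](e_j)$ modulo $I_n$ is a power of $v_n$. So this series
is regular on $\Lambda_{n,j-1}[[e_j]]$ and on its quotient by $v_n$. It
follows that $v_n$ is regular on $\Lambda_{n,j}$. Thus $A_H/I_n$ is good.

If $\chi^q$ is trivial on $H$, with $q$ a power of $p$, the same lowest
coefficient gives $v_n^se_\chi^k\in(e_\chi^{k+1})$ in $A_H/I_n$ for some
$s,k$. As $v_n$ is regular, the $f$-power torsion of $A_H/I_n$ and of
$\Lambda_{n,d}$ is killed by a single power $f^k$. Hence
$D_{H,n}\cong f^k(A_H/I_n)$. This is the kernel of the map onto
$A_H/(I_n,f^k)$, which is good by induction. So $D_{H,n}$ is good. We also
see that $D_{H,n}\otimes_A\Lambda$ is the image of $\Lambda_{n,d}$ in
$\Lambda_{n,d}[1/f]$.

The module $M[1/f]$ is killed by a power of $J_H$. The ring $\Phi_H$ is
coherent and $J_H$ is generated by a regular sequence, so the quotients of
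the $J_H$-adic filtration of $M[1/f]$ are finitely presented over $\Phi_H$.
By (c) and Landweber's theorem $M[1/f]$ has a finite filtration by comodules
with quotients $\Phi_H/I_n$. We use induction on its length. If the length
is zero then $M$ is supported in $\F'$. Otherwise take the primitive
generator of the first step and multiply it by a large power of $f$. This
gives an element of $M$ which generates a subcomodule, by (b), and which is
killed by the finitely generated kernel of $A\to D_{H,n}$. The subcomodule is
then isomorphic to $D_{H,n}$ as a module. The quotient is finitely presented
and has smaller length.
\end{proof}

It follows that finitely presented comodules supported in $\F$ are closed
under kernels, cokernels and extensions. By induction over cells the
Proposition applies to $MU^T_*(X)$ whenever $X$ is a closed $T$-manifold with
isotropy groups in $\F$.

\begin{lemma}\label{depth}
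If $H$ has rank $r$, the local cohomology $H^j_{J_1}(D_{H,n})$ vanishes for
$j\neq r$.
\end{lemma}

\begin{proof}
Since $D_{H,n}$ is good we may replace it by $D=D_{H,n}\otimes_A\Lambda$.
This is $\Lambda_{n,r}$, with all $q_i>1$, modulo its Euler torsion. We may
assume $D\neq0$. We claim that $D$ is complete with associated graded ring
$(L/I_{n+r})[e_1,\dots,e_r]$. Then $e_1,\dots,e_r$ is a regular sequence and
the Lemma follows.

The argument is that of Drinfeld \cite{Dr}. By induction the ring $D'$ for
the first $r-1$ factors of $H$ is a complete domain. The series $[p](x)$
over $D'$ is a series in $x^{p^n}$, and it vanishes at the $p^{r-1}$ distinct
points $e_\chi$ with $\chi^p=1$. So
$[p](x)=\vartheta(x)\prod_\chi(x-e_\chi)^{p^n}$, and
$\vartheta(0)\equiv v_{n+r-1}$ modulo $e_1,\dots,e_{r-1}$. The ring
$$
D'[[e_r]]\big/\vartheta([q_r/p](e_r))
$$
is therefore complete with the stated graded ring, and in particular a
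domain. Each omitted factor $[q_r/p](e_r)-e_\chi$ is a unit times the Euler
class of a non-trivial character. So this domain agrees with $D$ after
inverting Euler classes, and hence equals $D$.
\end{proof}

\subsection{Sphere bundles}

Let $\m=(p)+L_{>0}$. For a $T$-space $X$ let $P_*(X)\subset MU_*(X_T)$ be the
$L$-submodule generated by those stably complex manifolds which are spin and
have positive scalar curvature.

Let $E\subset T$ be an elementary abelian $p$-group of rank $r\geq1$. Choose
characters $\chi_1,\dots,\chi_r$ of $T$ which restrict to a basis of the
characters of $E$, and write $e_i=e_{\chi_i}$. Let $Y$ be a closed
$T$-manifold whose isotropy groups are finite $p$-groups with $p$-torsion
subgroup exactly $E$. For $k=(k_1,\dots,k_r)$ put
$S_k=\prod_iS(\chi_i^{\oplus k_i})$. Then $T$ acts freely on $Y\times S_k$, so
each $x\in MU^T_*(Y)$ gives classes $x\times S_k\in MU_*(Y_T)$.

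\begin{lemma}\label{spheres}
Given $x$ there is a representation $V$ with $V^E=0$ such that
$(e_Vx)\times S_k\in P_*(Y)+\m MU_*(Y_T)$ for all but finitely many $k$.
\end{lemma}

\begin{proof}
Represent $x$ by a map from a representation sphere to
$\operatorname{Th}(\xi)\wedge Y_+$, where $\xi$ is the tautological bundle
over a Grassmannian. Its restriction to the $E$-fixed sphere represents
$e_Vx$ for some $V$ with $V^E=0$. Take the preimage of the total space of
$\xi^E$, and over it the total space $\mathcal U$ of a complement to $\xi^E$.
This is an open stably complex $T/E$-manifold over $Y$, with a smooth map
$s=(s_1,\dots,s_u)$ to a sum of characters of $T/E$ whose zero set is
compact. The class $e_Vx$ is the localized Euler class of $s$, capped with
the Euler class of $\xi/\xi^E$.

Shrink $\mathcal U$ to a relatively compact neighbourhood of the zero set. For
small generic $\epsilon_j$ the equations $|s_j|^2+t_j^2=\epsilon_j^2$ define
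a closed manifold $W\subset\mathcal U\times\RR^u$. Each pair $(s_j,t_j)$ maps
$W$ to a Riemann sphere, and we pull back the line bundle of the north pole.
The sum of these line bundles has a section which vanishes only where $s=0$
and all $t_j>0$, and which agrees with $s$ nearby. So $e_Vx$ is the image of
$e(\zeta)\cap[W]$ for a complex $T$-bundle $\zeta$ on $W$.

We now compute modulo $\m$, where Euler classes of line bundles are additive.
Treat the components of $W$ separately, and replace $W$ by the flag bundle of
the $E$-isotypic summands of $\zeta$. Some monomial in the tautological Euler
classes pushes forward to $\pm1$ modulo $\m$, so we may assume that $\zeta$ is
a sum of line bundles. Each of these is the product of a monomial in the
$\chi_i$ with a line bundle $\gamma_j$ on which $E$ acts by $\chi_1$. Suppose
$k_1$ is the largest entry of $k$. Capping with $e_i$ only lowers $k_i$ by
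one. So it is enough to treat the classes
$\prod_{j\in I}e(\gamma_j)\cap[W\times S_k]$ for large $k_1$.

Near each orbit $\gamma_j\chi_1^{-1}$ is the $p$-th power of a character.
Finitely many such neighbourhoods cover $W$, so $e(\gamma_j)-e_1$ acts
nilpotently modulo $\m$. Hence $e(\gamma_j)^q\equiv e_1^q$ for some power $q$
of $p$. Write $\sigma(V_1)$ for the class of
$S(V_1)\times\prod_{i>1}S(\chi_i^{\oplus k_i})$, where $V_1$ is a bundle over
$W$ on which $E$ acts by $\chi_1$. Then
$e(V_1')\cap\sigma(V_1\oplus V_1')=\sigma(V_1)$. Applying
$\prod_Ie(\gamma_j)^{q+1}$ to
$\sigma(\chi_1^{\oplus k_1}\oplus\bigoplus_I\gamma_j^{\oplus q})$ we get
$$
\prod_{j\in I}e(\gamma_j)\cap[W\times S_k]\equiv
\sigma\Big(\chi_1^{\oplus(k_1-q|I|)}\oplus
\bigoplus_{j\in I}\gamma_j^{\oplus(q-1)}\Big).
$$
The quotient $M$ of the manifold on the right by $T$ is a bundle over the
orbifold $W/T$. Its fibre is a product of round spheres, one of dimension at
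least three. Shrinking the fibres of a connection metric gives positive
scalar curvature.

It remains to make $M$ spin. Its first Chern class comes from a $T$-line
bundle $\Delta$ on $W$. The isotropy groups act trivially on an odd power of
$\Delta$, so this power is induced by an invariant map $W\to\CC P^m$ with $m$
odd. Pull $W$ and $M$ back along a generic translate of the map
$\CC P^m\to\CC P^m$ which squares the coordinates. The resulting manifold is
a bundle of the same kind and has even first Chern class. Its class is
$2^m[M]$ modulo $\m$.
\end{proof}

\begin{prop}\label{torusfg}
Let $X$ be a closed $T$-manifold whose isotropy groups are finite $p$-groups.
Then $MU_*(X_T)/P_*(X)$ is finitely generated over $L$.
\end{prop}

\begin{proof}
We use induction on the number of elementary abelian subgroups with a fixed
point. If the action is free then $X_T\simeq X/T$ is a finite complex and the
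claim holds. Otherwise let $E$ be a maximal such subgroup, and use the
notation above with $Y=X^E$. Choose a representation $U$ with $U^E=0$ such
that $U^H\neq0$ for each subgroup $H$ of an isotropy group with
$E\not\subset H$.

Let $M=MU^T_*(Y)$ and $\mathfrak a=(e_1,\dots,e_r)$. The union of the
$Y\times S_k$ is equivalent to $Y\times ET$. So there is a spectral sequence
from $H^*_{\mathfrak a}(M)$ to $MU_*(Y_T)$, whose edge map on $H^r$ sends
$x/\prod e_i^{k_i}$ to $x\times S_k$. Let $\mathcal D\subset MU_*(X_T)$ be the
image of $H^r_{\mathfrak a}(M)$.

Filter $M$ as in Proposition \ref{filtration}. On each quotient $D_{H,n}$ the
ideals $\mathfrak a$ and $J_1$ have the same image. If $H$ has rank less than
$r$ then $e_U$ annihilates $D_{H,n}$. So by Lemma \ref{depth} a power of $e_U$
annihilates $H^j_{\mathfrak a}(M)$ for $j<r$. A power of $e_U$ also
annihilates $MU_*(X_T,Y_T)$. Hence $e_U^sMU_*(X_T)\subset\mathcal D$ for
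some $s$.

If $\chi$ is non-trivial on $E$, then $M/e_\chi M$ is filtered by modules over
rings $A_{H'}$ with $H'$ of rank less than $r$. In such a ring $\mathfrak a$
has fewer than $r$ generators. So $H^r_{\mathfrak a}(M/e_\chi M)=0$, and
$H^r_{\mathfrak a}(M)$ is divisible by $e_\chi$. It follows that
$$
MU_*(X_T)=\mathcal D+\ker(e_U^s).
$$
The second summand comes from $X\times S(U^{\oplus s})$, to which the
inductive hypothesis applies. By the filtration $M/\mathfrak aM$ is generated
over $L$ by finitely many elements $x$. By divisibility the corresponding
classes $(e_Vx)\times S_k$ of Lemma \ref{spheres} generate $\mathcal D$
over $L$. Thus $MU_*(X_T)/P_*(X)$ is finite dimensional modulo $\m$, and
Nakayama's lemma finishes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{odd}]
Embed $G$ in $U(d)$ and let the maximal torus act on $X=U(d)/G$. Then
$X_T\to BG$ is a flag bundle, so it is onto in complex bordism. At odd primes
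$MU_*(BG)$ maps onto $\Omega^{SO}_*(BG)\cong\Omega^{Spin}_*(BG)$. By
Proposition \ref{torusfg} the module $Q_*(G)$ is finitely generated over the
ring $Q_*(1)$. This ring is a finitely generated $\ZZ[b]$-module by
\cite{GL,St92}.
\end{proof}

\section{Proof of the main results}
\label{Sec:Proof}

\begin{proof}[Proof of Theorem \ref{fg}]
We reduce to Sylow subgroups $G_p$ as in \cite{KS}. By the transfer
$Q_*(G_p)_{(p)}$ maps onto $Q_*(G)_{(p)}$, and $Q_*(1)$ maps onto $Q_*(G)$
after inverting $|G|$. By Theorems \ref{two} and \ref{odd} there is a finite
set in $Q_*(G)$ which generates each of these finitely many localizations. It
then generates $Q_*(G)$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{main}]
We use the spin case for (1), and the oriented case with the character
$w_1(M)$ for (2). If $n=\dim M\geq5$, the bordism theorem says that $M$ has a
psc metric if and only if its class in $Q_n(G)$ vanishes, see
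\cite{GL,RS01,EF}.

In the oriented case Theorem \ref{fg} shows that $Q_n(G)=0$ for large $n$.
There are only finitely many characters $G\to\{\pm1\}$, so (2) follows.

In the spin case the stable theorem of Rosenberg and Stolz \cite{RS95} says
that if $\alpha_G(M)=0$ then $b^k[M]=0$ in $Q_*(G)$ for some $k$. The
elements killed by a power of $b$ form a submodule of $Q_*(G)$, which is
finitely generated by Theorem \ref{fg}. It is therefore killed by one power of
$b$, and so it is non-zero in only finitely many degrees. Above these degrees
$\alpha_G(M)=0$ implies $\Rpsc(M)\neq\emptyset$. Together with the
implications in the Introduction this proves (1).
\end{proof}

\end{document}
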